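\documentclass[11pt]{article}
\usepackage{enumerate,amsmath,amssymb,amsthm,hyperref}

\title{The classification of scattered linearized polynomials over $\mathbb F_{q^n}$ for odd $n$ and $q\ge13$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Fq}{{\F_q}}
\newcommand{\Fqn}{\F_{q^n}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
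\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle

\begin{abstract}
For every odd $n\ge3$ and every prime power $q\ge13$, any scattered $q$-polynomial over $\Fqn$ is proved to be equivalent to a monomial or to a Lunardon-Polverino binomial. The bound on $q$ does not depend on $n$, and nothing is assumed on the degree or on the number of terms. For these $q$ and $n$ this classifies the maximum scattered linear sets of $\PG(1,q^n)$, and the linear MRD-codes in $\F_q^{n\times n}$ with left idealiser $\Fqn$ and minimum distance $n-1$. The rational points needed in the proof are obtained from the Hodge index theorem.
\end{abstract}

\section{Introduction and preliminaries}

Let $q$ be a prime power. A \emph{$q$-polynomial} $f(x)=\sum_{i=0}^{n-1}a_ix^{q^i}\in\Fqn[x]$ defines an $\Fq$-subspace of $\Fqn^2$ and an \emph{$\Fq$-linear set} of $\PG(1,q^n)$, namely
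\[
U_f=\{(x,f(x))\colon x\in\Fqn\},\qquad L_f=\{\la u\ra_{\Fqn}\colon u\in U_f,\ u\neq0\}.
\]
An $\Fq$-subspace $U$ of $\Fqn^2$ is \emph{scattered} if $U\cap\lambda U=\{0\}$ for all $\lambda\in\Fqn\setminus\Fq$. If $U_f$ is scattered, then $f$ is called a \emph{scattered polynomial} and $L_f$ a \emph{maximum scattered linear set}. Up to projectivities, all maximum scattered linear sets of the line have this form. Two $q$-polynomials will be called \emph{equivalent} if their subspaces lie in the same orbit of $\GL(2,q^n)$.

A subset of $\F_q^{n\times n}$ whose distinct elements differ by matrices of rank at least $d$ has size at most $q^{n(n-d+1)}$. In case of equality it is an \emph{MRD-code} with parameters $(n,n,q;d)$. The \emph{left idealiser} of a linear code $\cC$ is the algebra of the matrices $X$ such that $X\cC\subseteq\cC$. Sheekey \cite{Sh} showed that $f$ is scattered precisely when $\cC_f=\la x,f(x)\ra_{\Fqn}$ is an MRD-code with parameters $(n,n,q;n-1)$.

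The classical scattered polynomials are, for $\gcd(s,n)=1$,
\begin{equation}\label{e:known}
x^{q^s}\qquad\mbox{and}\qquad \delta x^{q^s}+x^{q^{n-s}},\quad \N_{q^n/q}(\delta)\notin\{0,1\}.
\end{equation}
They are said to be of \emph{pseudoregulus type} \cite{BL} and of \emph{LP-type} \cite{LP,LTZ,Sh}, respectively. Longobardi and Zanella \cite{LZ} found a third family covering infinitely many $n$, starting from
\[
x^q+x^{q^{t-1}}-x^{q^{t+1}}+x^{q^{2t-1}},\qquad n=2t.
\]
This family has since been enlarged several times, see \cite{GGLT,survey}. Like the other examples listed in \cite{survey} besides \eqref{e:known}, it requires $n$ to be even. The question arises whether anything similar exists for odd $n$.

Maximum scattered linear sets of $\PG(1,q^n)$ have been classified for $n\le4$ \cite{CsZ}, for $n=5$ by Longobardi and Pepe \cite{LoPe} building on \cite{LLZ}, and for $q=2$ by Payne \cite{Pa}. The results on exceptional scattered polynomials \cite{BGZ,BM,BZ,FM} concern the case where $n$ is large with respect to the $q$-degree. In \cite{BGGM} the scattered binomials are determined for $n$ prime and $q$ large.

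In this paper the question is answered for all odd $n$ at once, over any fixed field of order at least $13$. More precisely, Theorem \ref{t:main} states that
\begin{quote}
\emph{if $n\ge3$ is odd and $q\ge13$, then every scattered $q$-polynomial over $\Fqn$ is equivalent to one of the polynomials \eqref{e:known}.}
\end{quote}

As in \cite{LZ}, the starting point is the equation $f(\lambda x)=\lambda f(x)$. Its determinant is a polynomial $\Delta$ of degree $n$ in the conjugates of $\lambda$. The idea that a determinant without rational zeros has to split goes back to Menichetti's work on semifields \cite{Me}, and rational points on auxiliary varieties are also the tool of \cite{BGGM,LoPe}. The usual Lang-Weil bound, however, says nothing about $\Delta$ when $q$ is fixed and $n$ grows. It is replaced here by an argument on a surface, modelled on the proof of Weil's theorem by Mattuck, Tate and Grothendieck \cite[Exercise V.1.10]{Ha}, which exploits the fact that $\Delta$ is quadratic in each variable. The use of a submodular function in Section \ref{s:norm} is in the spirit of Hamidoune's isoperimetric method, cf.\ \cite{BSZ}.

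The paper is structured as follows. In Section \ref{s:det} the possible factorizations of $\Delta$ are described. Section \ref{s:points} contains the bound on rational points. In Section \ref{s:split} it is deduced that $\Delta$ is a multiple of $\N_{q^n/q}(\lambda-\lambda^{q^s})$. The subspaces with this property are determined, for any $q$, in Section \ref{s:norm}. The consequences for linear sets and MRD-codes are drawn in the last section.

Throughout, $K$ is the algebraic closure of $\Fq$, and varieties are taken over $K$. Generic points have their coordinates in a large algebraically closed extension of $K$. The transcendence degree of $K(x)$ over $K$ is denoted by $\td(x)$, and that of $K(x,y)$ over $K(y)$ by $\td(x/y)$.

\section{The determinant of a scattered subspace}\label{s:det}

Let $V=\bigoplus_{i\in\ZZ/n}V_i$ with $V_i=K^2$. Define $\varphi$, both on $V$ and on $(\PP^1)^n$, by $(\varphi v)_{i+1}=v_i^q$, the power being taken coordinatewise. The map $u\mapsto(u^{q^i})_i$ identifies $\Fqn^2$ with the set of fixed vectors, and $V$ with $K\otimes_{\Fq}\Fqn^2$. The fixed points of $\varphi$ in $(\PP^1)^n$ are the points $(\lambda^{q^i})_i$ with $\lambda\in\Fqn\cup\{\infty\}$; they will be called \emph{rational}. If $g$ is a polynomial in the coordinates $w_i$ of $(\PP^1)^n$, then $\sigma g$ is obtained by raising the coefficients to the $q$-th power and replacing $w_i$ by $w_{i+1}$. Thus $(\sigma g)(\varphi w)=g(w)^q$.

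Write $w_i=\beta_i/\alpha_i$, and let the \emph{bracket} $[w_i,w_j]$ be the homogenization of $w_i-w_j$. A \emph{form} is a polynomial homogeneous in each pair $(\alpha_i,\beta_i)$. An \emph{invariant} is a form fixed by the simultaneous action of $\SL(2,K)$ on all pairs. The following facts hold in any characteristic.
\begin{itemize}
\item[-] The factors of an invariant are invariants, since the group is connected and has no nontrivial characters.
\item[-] Each monomial of an invariant has the same total degree in the $\alpha_i$ as in the $\beta_i$. So the sum of the degrees of an invariant is even.
\item[-] An invariant of at most three points is a constant times a product of brackets. In particular, a nonconstant invariant vanishes when all its variables coincide.
\end{itemize}

Let $U$ be an $n$-dimensional $\Fq$-subspace of $\Fqn^2$, and let $\cU$ be its $K$-span in $V$. Define $\Delta$, up to a constant, as the determinant of
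\begin{equation}\label{e:delta}
\cU\oplus\cU\longrightarrow V,\qquad (x,y)\mapsto(\alpha_iy_i-\beta_ix_i)_i .
\end{equation}
This is an invariant of degree two in each variable, and $\sigma\Delta$ is proportional to $\Delta$. For $w\in K^n$ it is the determinant of
\[
M(w)\colon\cU\longrightarrow V/\cU,\qquad x\mapsto wx+\cU,\quad\mbox{where } wx=(w_ix_i)_i .
\]
If $U=U_f$ and $(a_{ij})$ is the Dickson matrix of $f$, then $\Delta=\det((w_i-w_j)a_{ij})$. At the rational point given by $\lambda\in\Fqn$, the map $M(w)$ is the $K$-linear extension of $u\mapsto\lambda u+U$. Hence \emph{$U$ is scattered if and only if the only rational zeros of $\Delta$ are the $q+1$ points with $\lambda\in\Fq\cup\{\infty\}$.}

A tuple all of whose entries are equal to $a$ will be denoted by $\bar a$.

\begin{proposition}\label{p:factors}
Let $n\ge3$ be odd and $U$ scattered. Then $\Delta=g_0\cdots g_{m-1}$, where $m$ divides $n$ and the $g_j$ are distinct irreducible invariants, permuted transitively by $\sigma$ up to constants. If $m>1$, there is an $s$ coprime to $m$ with the following property. Let the \emph{block} $B_j$ consist of the variables $w_i$ with $i\equiv js\pmod m$. Then $g_j=g_j(B_j,B_{j+1})$ has degree one in each variable of these two blocks and, up to a nonzero constant,
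\begin{equation}\label{e:diag}
g_j(\bar a,y)=\prod_l[a,y_l],\qquad g_j(x,\bar a)=\prod_l[x_l,a].
\end{equation}
\end{proposition}

\begin{proof}
Let $g$ be an irreducible factor of $\Delta$, with a $\sigma$-orbit of length $m$. The product of the orbit has the same degree in all variables. This degree is not one, because $n$ is odd. So the product is $\Delta$.

The degrees $d_i$ of $g$ have period $e=\gcd(m,n)$, and $(m/e)(d_0+\cdots+d_{e-1})=2$. If $m=2e$, the sum of all the $d_i$ is the odd number $n/e$. Therefore $m=e$ divides $n$.

Let $m>1$. If $g$ involved only one residue class modulo $m$, it would vanish at the rational points with $\lambda\in\F_{q^m}$. So it may be assumed that $g$ involves the classes of $0$ and $s$, with all degrees equal to one. Setting the variables of these classes equal to $a$ and $b$, respectively, turns $g$ into $c[a,b]^{n/m}$. Again by considering $\lambda\in\F_{q^m}\setminus\Fq$, one gets $c\neq0$ and $\gcd(s,m)=1$. Finally, $g$ has total degree $n/m$ in the $\beta_i$. So $g(\bar\infty,y)$ is a multiple of $\prod_l[\infty,y_l]$, and \eqref{e:diag} follows by invariance and symmetry.
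\end{proof}

\section{Rational points on a stable component}\label{s:points}

In this section $n$ need not be odd. Two preliminary results are required.

\begin{lemma}\label{l:red}
Let $E$ be an absolutely irreducible form of bidegree $(2,2)$ over an extension of $K$. For each of the bidegrees $(1,0)$, $(0,1)$, $(1,1)$ there is a polynomial over $K$, of degree at most six in the nine coefficients, which vanishes on all forms having a factor of that bidegree, but not on $E$.
\end{lemma}

\begin{proof}
Write $E=aY^2+bY+c$, with $a,b,c$ binary quadratic forms in $X$. A factor of bidegree $(1,0)$ is a common root of $a,b,c$. It is detected by the resultants of pairs of linear combinations of them, which have degree four. The case $(0,1)$ is symmetric.

Consider the bidegree $(1,1)$ for odd $q$. The quartic $b^2-4ac=\sum d_iX^i$ is a square for a product of two $(1,1)$-forms, whereas for $E$ it has a simple root. The cubic $8d_0^2d_3-4d_0d_1d_2+d_1^3$ vanishes on squares, but not when $d_0=0\neq d_1$. So one of its images under $\SL(2,K)$ will do.

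For even $q$, lift the $(2,2)$-forms linearly to quadratic forms in four variables, and let $Q$ be the Segre quadric. A form $E'$ has a factor of bidegree $(1,1)$ if and only if some $E'+\lambda Q$ is a product of linear forms. This means that its Pfaffian and the half-discriminants of all its plane sections vanish. These are homogeneous in $(E',\lambda)$, of degree two and three respectively, and the Pfaffian is monic in $\lambda$. They have a common root $\lambda$ if and only if the Pfaffian has zero resultant with every linear combination of the half-discriminants. These resultants have degree six.
\end{proof}

\begin{lemma}\label{l:adj}
Let $\cA$ be a smooth projective variety of dimension $m+2$, let $W$ be the common zero scheme of sections of line bundles $L_1,\ldots,L_m$, and put $L=\omega_\cA\otimes L_1\otimes\cdots\otimes L_m$. Let $S$ be a two-dimensional component of $W$, and $\pi\colon\tilde S\to S$ the minimal resolution of its normalization. If $\Gamma\subset\tilde S$ is a smooth irreducible curve whose image contains a smooth point of $W$, then
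\[
\Gamma^2\ge 2g(\Gamma)-2-\pi^*L\cdot\Gamma .
\]
\end{lemma}

\begin{proof}
Locally, map the Koszul complex of the sections to a free resolution of $\cO_S$, and dualize. This gives a canonical map $\omega_S=\mathcal Ext^m(\cO_S,\omega_\cA)\to L|_S$, which is the adjunction isomorphism where $W$ is smooth. Compose it with the trace map of the normalization. It follows that $K_{\tilde S}=\pi^*L-R$, where $R$ lies over the singular locus of $W$ and its non-exceptional part is effective.

By minimality, $K_{\tilde S}$ has nonnegative degree on each exceptional curve. So the exceptional part of $R$ has nonpositive degree on each of them. Their intersection matrix is negative definite, whence this part is effective too. Thus $R\cdot\Gamma\ge0$, and the adjunction formula gives the claim.
\end{proof}

\begin{theorem}\label{t:points}
Let $q\ge13$. Let $g_0,\ldots,g_{m-1}$ be forms on $(\PP^1)^n$, permuted by $\sigma$ up to constants, whose product has degree two in each variable. Let $Z$ be their common zero scheme, and assume $d=n-m\ge4$ and the following.
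\begin{itemize}
\item[$(\ast)$] There are nonzero polynomials $\Theta(X_1,\ldots,X_d)$ and $H(X_1,\ldots,X_{d+1})$, of degree at most four and two, respectively, in each variable, such that over the open set $\Theta\neq0$ of $K^d$ the projection $(w_1,\ldots,w_{d+1})$ maps $Z$ isomorphically onto the hypersurface $H=0$. Here $H$ is regarded as a binary quadratic form in its last variable.
\end{itemize}
Then any $\varphi$-stable component $Y$ of $Z$ of dimension $d$ and multiplicity one has at least $\theta/52>q+1$ rational points, where $\theta=(q^d-1)/(q-1)$.
\end{theorem}

\begin{proof}
\textsl{Step 1: coordinates.} The map $\sigma$ induces an automorphism of the field $K(Y)$ with $\sigma w_i=w_{i+1}$. If $dw_{j+1}$ lies in the span of $dw_1,\ldots,dw_j$, then so do all the following differentials. Hence $w_1,\ldots,w_d$ is a separating transcendence basis.

By $(\ast)$, $Y$ corresponds to a simple irreducible factor $G$ of $H$, separable of degree $k\in\{1,2\}$ in $X_{d+1}$, and $K(Y)=K(w_1,\ldots,w_{d+1})$. Then also $K(Y)=K(w_0,\ldots,w_d)$, with the relation $F=\sigma^{-1}G$. So $F$ is separable of degree $k$ in $X_0$, and $G$ has degree $k$ in $X_1$.

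\medskip
\textsl{Step 2: $G$ is absolutely irreducible as a polynomial in $X_1,X_{d+1}$ over $K(X_2,\ldots,X_d)$.} For an interval $I$ of at most $d$ indices let $K_I=K(w_i\colon i\in I)$, and let $K_I'$ be its algebraic closure in $K(Y)$. By Step 1, $K_I'/K_I$ is separable of degree at most two, and this degree depends only on $|I|$. It has to be shown that the degree is one for $|I|=d-1$.

Otherwise let $j$, $1\le j\le d-1$, be the least length for which it is two. Then $K'_{[1,j+1]}$ is generated over $K_{[1,j+1]}$ by $K'_{[1,j]}$, and also by $K'_{[2,j+1]}$. Extend the constants from $K_{[2,j]}$ to its algebraic closure $\Omega$; by the minimality of $j$ the extensions remain quadratic. One obtains a separable quadratic extension of $\Omega(w_1,w_{j+1})$ that is induced both from $\Omega(w_1)$ and from $\Omega(w_{j+1})$. By the first description it ramifies along some line $w_1=\mathrm{const}$ of $\PP^1\times\PP^1$; by the second it does not. This is a contradiction.

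\medskip
\textsl{Step 3: two points on one curve.} Let $t$ be an indeterminate and
\[
\tau=(t,t^q,\ldots,t^{q^{d-1}}).
\]
Since $q\ge13$, a nonzero polynomial over $K$ of degree at most $12$ in each variable does not vanish at $\tau$. This applies to $\Theta$, to the discriminant of $H$, and to the leading coefficients and discriminants of $F$ and $G$ with respect to $X_0$ and $X_{d+1}$. Together with Step 2 it also shows that the curve
\[
E\colon\quad G(X,t^q,\ldots,t^{q^{d-1}},X')=0
\]
is absolutely irreducible of bidegree $(k,k)$: use Lemma \ref{l:red} if $k=2$, and the determinant of a $(1,1)$-form if $k=1$.

The polynomial $G(\tau,X')$ has degree $k$ in $X'$ and at most $2\theta$ in $t$. So it has an irreducible factor of degree $\gamma\ge1$ in $X'$ and at most $2\gamma\theta/k$ in $t$. Let $\eta$ be a root of this factor, and $C$ the smooth projective curve with function field $K(t,\eta)$. On $C$,
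\[
\deg t=\gamma\le2,\qquad \deg\eta\le2\gamma\theta/k .
\]
Let $P$ be the $K(C)$-point of $Y$ with $(w_1,\ldots,w_{d+1})=(\tau,\eta)$, and put $P'=\varphi P$. Both points lie in the fibre $Z_0$ of $Z$ defined by
\begin{equation}\label{e:frozen}
(w_2,\ldots,w_d)=(t^q,\ldots,t^{q^{d-1}}).
\end{equation}

The scheme $Z$ and the hypersurfaces $F=0$ and $G=0$ are \'etale over $\tau$. So $Z_0$ is a smooth curve near $P$, and the birational projections of $Y$ onto these two hypersurfaces are local isomorphisms at $P$. Applying $\varphi$, the map $(w_2,\ldots,w_{d+1})$ is \'etale on $Z$ at $P'$, and the projection onto $G=0$ is a local isomorphism at $P'$. Therefore $P$ and $P'$ are smooth points of $Z_0$ lying on one and the same component $E_0$, which is birational to $E$.

\medskip
\textsl{Step 4: the Hodge index theorem.} By the substitution \eqref{e:frozen}, the $g_j$ become sections of line bundles on $\cA=(\PP^1)^{m+1}\times C$. Let $S\subset\cA$ be the closure of $E_0$, and use the notation of Lemma \ref{l:adj}. As $\prod g_j$ has degree two in each variable, $L$ is the pull-back of a line bundle on $C$ of degree
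\[
2g(C)-2+2\gamma(q+\cdots+q^{d-1}).
\]
The points $P,P'$ define sections of $\tilde S\to C$, denoted by the same letters, and the lemma yields
\[
P^2\ge-2\gamma\theta,\qquad P'^2\ge-2\gamma\theta .
\]
Let $\Phi$ be the class of a fibre of $\tilde S\to C$, and $B$ the class of a fibre of $w_{d+1}\colon\tilde S\to\PP^1$. Since $w_{d+1}(P)=\eta$ and $w_{d+1}(P')=t^{q^d}$,
\[
B^2=0,\quad B\cdot\Phi=k,\quad B\cdot P\le2\gamma\theta/k,\quad B\cdot P'=\gamma q^d>12\gamma\theta .
\]
Put $r=13/6$ and $D=P'-rP+\frac{r-1}{k}B$. Then $D\cdot\Phi=0=\Phi^2$, so that $D^2\le0$ by the Hodge index theorem \cite[Theorem V.1.9]{Ha}. Expanding,
\[
r\,P\cdot P'\ \ge\ \gamma\theta\left((r-1)\Bigl(\frac{12}k-\frac{2r}{k^2}\Bigr)-1-r^2\right).
\]
The last factor is $1/24$ for $k=2$ and $13/4$ for $k=1$. Hence $P\cdot P'\ge\gamma\theta/52$.

\medskip
\textsl{Step 5: counting.} If the two sections meet over $p\in C$, then $P(p)=P'(p)=\varphi(P(p))$ is a rational point of $Y$, with $w_1=t(p)$. Now $w_1(P)=t$, while $w_1(P')$ is a $q$-th power and so is constant to order $q$ at $p$. Thus the sections are distinct, and their intersection multiplicity over $p$ is at most the ramification index of $t$ at $p$. So each value of $t$ contributes at most $\gamma$ to $P\cdot P'$, and there are at least $\theta/52$ rational points. Finally, $d\ge4$ gives $\theta\ge(q+1)(q^2+1)>52(q+1)$.
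\end{proof}

\section{Complete splitting of the determinant}\label{s:split}

Theorem \ref{t:points} will exclude at once that $\Delta$ is irreducible. For composite $n$ the intermediate factorizations have to be dealt with as well.

\begin{proposition}\label{p:stable}
In the situation of Proposition \ref{p:factors}, let $1<m<n$. Then the common zero scheme $Z$ of the $g_j$ has pure dimension $n-m$, and it has a $\varphi$-stable component of multiplicity one.
\end{proposition}

\begin{proof}
Both $m$ and the size $\nu=n/m$ of the blocks are odd and at least three. By \eqref{e:diag}, the form $g_j(x,\cdot)$ is never zero, and up to scalars it determines $x$ up to the order of the entries. The same holds for $g_j(\cdot,y)$.

A \emph{slice} of $g_j$ is the $(1,1)$-form obtained by fixing all its variables but two. Generic slices are irreducible, by Gauss's lemma. A factorization of a multilinear form separates the variables, so $g_j(x,\cdot)$ and $g_j(\cdot,y)$ are absolutely irreducible for generic $x$ and $y$.

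\medskip
\textsl{Step 1: every component $Y$ of $Z$ has dimension $n-m$ and projects onto each block.} Consider the points of $Z$ with $B_0=\bar a$, for a fixed $a$. By \eqref{e:diag}, $a$ occurs in $B_1$, and also in $B_{m-1}$, say in position $k$. The blocks $B_1,\ldots,B_{m-2}$ depend on at most $(m-2)(\nu-1)$ parameters. The block $B_{m-1}$ depends on $\nu-2$ more, unless $g_{m-2}(B_{m-2},\cdot)$ vanishes identically when its $k$-th argument is $a$. In that case $a$ occurs in $B_{m-2}$, and this block depends on at most $\nu-2$ parameters, since the invariant $g_{m-2}$ is not divisible by a bracket; each of the other $m-2$ blocks adds at most $\nu-1$. So the set under consideration has dimension at most
\[
(m-2)(\nu-1)+\nu-2=n-m-\nu .
\]
The projection of $Y$ to $B_0$ is closed and $\SL(2,K)$-stable, hence contains $\bar a$. As $\dim Y\ge n-m$, the claim for $B_0$ follows from the theorem on the dimension of fibres. The other blocks are treated in the same way.

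\medskip
\textsl{Step 2: transcendence degrees.} Take a generic point of $Y$. Let $z$ be one of its blocks, and $x,y$ the two neighbours of $z$. The two equations for $z$ are irreducible by Step 1. If they were proportional, $x$ would be a permutation of $y$, and $\dim Y\le\nu+(m-2)(\nu-1)<n-m$. So $z$ has transcendence degree at most $\nu-2$ over the other blocks. These have transcendence degree at most $\nu+(m-2)(\nu-1)$. The two bounds add up to $n-m$, so both are attained.

It follows that any $j\le m-1$ consecutive blocks have transcendence degree $\nu+(j-1)(\nu-1)$. In particular, $(B_j,B_{j+1})$ is a generic zero of $g_j$. Moreover,
\begin{equation}\label{e:xy}
\td(x,y)=2\nu-1\ \mbox{ if } m=3,\qquad \td(x,y)=2\nu\ \mbox{ if } m>3.
\end{equation}
Indeed, let $m>3$ and let $u\neq z$ be the other neighbour of $y$. As just seen, $u$ has transcendence degree at most $\nu-2$ over its two neighbours. Hence $\nu+(m-2)(\nu-1)\le\td(x,y)+(m-4)(\nu-1)+\nu-2$.

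\medskip
\textsl{Step 3: there are positions $k\neq l$ in the block $z$ such that, on every component, $z_k$ and $z_l$ are algebraic over the other $n-2$ coordinates.} Denote by $g(x,z)$ the factor that involves $x$ and $z$. Setting $x_i=\infty$ for all $i\neq j$ turns it, up to a constant, into a translation invariant linear form
\begin{equation}\label{e:kappa}
x_j-\sum_k\kappa_{jk}z_k,\qquad \sum_k\kappa_{jk}=1 .
\end{equation}

Suppose that the pair $k,l$ fails on some component, and let $z'$ be the tuple of the other $\nu-2$ entries of $z$. Both $(x,z')$ and $(y,z')$ are generic. So the two equations for $z$ have irreducible slices in $(z_k,z_l)$. Having a transcendental common zero, the slices define the same point $\rho$ in the space $\PP^3$ of $(1,1)$-forms. Furthermore, $\td(z'/x,y)\ge\nu-3$ by Step 2.

Let $A\subseteq\PP^3$ be the closure of the set of slices of $g$, for $z'$ fixed and $x$ variable. Since $\rho$ is rational over $K(y,z')$,
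\begin{equation}\label{e:A}
\td(x,y)+\nu-3\ \le\ \td(x,y,z')\ \le\ (2\nu-2)+(\nu-\dim A).
\end{equation}
Take $j$ with $(\kappa_{jk},\kappa_{jl})\neq(0,0)$; it exists, as $\sum_j\kappa_{jk}=1$ by \eqref{e:diag}. By \eqref{e:kappa}, $A$ contains the line $\ell_j$ spanned by $1$ and $\kappa_{jk}z_k+\kappa_{jl}z_l$. By the invariance of $g$, it contains all images of $\ell_j$ under $\SL(2,K)$. These do not all coincide, since the orbit of the point $1$ is a conic. Thus $\dim A\ge2$. Now \eqref{e:xy} and \eqref{e:A} force
\[
m=3,\qquad \dim A=2,\qquad \td(x/y,z')=\nu-2,
\]
and $A$ is the closure of the union of the images of $\ell_j$.

A form $c_{11}z_kz_l+c_{10}z_k+c_{01}z_l+c_{00}$ has the invariants $\tr=c_{10}-c_{01}$ and $\det=c_{11}c_{00}-c_{10}c_{01}$. So $A$ satisfies
\begin{equation}\label{e:quadric}
(\kappa_{jk}-\kappa_{jl})^2\det+\kappa_{jk}\kappa_{jl}\tr^2=0 .
\end{equation}
As $\det\rho\neq0$, both $\kappa_{jk}$ and $\kappa_{jl}$ are nonzero.

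Assume now that every pair fails. Then, by what has just been shown and \eqref{e:kappa}, no $\kappa_{jk}$ is zero.
\begin{itemize}
\item[-] \textsl{Case 1: $\kappa_{jk}\neq\kappa_{jl}$ for some $j,k,l$.} The quadric \eqref{e:quadric} meets the plane $\tr=0$ in a smooth conic. So it is a smooth quadric or a cone, and it equals $A$. The dominant map from the variables $(x,z')$ to $A$ sends coordinate lines into lines, so each variable moves the slice along a fixed ruling. By \eqref{e:kappa}, any $x_j$ and any entry of $z'$ can move it along the same line $\ell_j$. Hence all variables belong to the same ruling. Then the image lies in a single line, a contradiction.
\item[-] \textsl{Case 2: otherwise.} By \eqref{e:quadric}, $\tr=0$ for all pairs, that is, $g$ is symmetric in the entries of $z$. Then $x\mapsto g(x,\cdot)$ is a morphism with finite fibres from $(\PP^1)^\nu$ to the space $\PP^\nu$ of symmetric multilinear forms. Fix a pair and a component on which it fails. The forms whose slice at $z'$ is a multiple of $\rho$ make up a subspace of dimension $\nu-2$, defined over $K(y,z')$. The locus of $x$ over $K(y,z')$ has the same dimension, so it maps onto this subspace. If $a$ is an entry of $z'$, the form $g(\bar a,\cdot)$ has slice zero, and so the locus contains $\bar a$. But the locus satisfies the equation that links $x$ and $y$. By \eqref{e:diag}, $a$ is an entry of $y$, although $(y,z')$ is generic: a contradiction again.
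\end{itemize}

\textsl{Step 4: conclusion.} Let $h_i$ be the class of the hypersurface $w_i=\mathrm{const}$, and $H_j$ the sum of the $h_i$ over $B_j$. By Step 1, the cycle of $Z$ has class $\prod_j(H_j+H_{j+1})$. In this product a squarefree monomial has coefficient two if it takes one variable from each block. The same is true if it takes two variables from one block, none from another, and one from each of the rest.

Choose $z_k,z_l$ as in Step 3, and one variable in each block other than $z$ and $y$. By Steps 2 and 3, the remaining $n-m$ variables form a transcendence basis on every component. So every component contributes to the corresponding coefficient, and $Z$ has at most two components, counted with multiplicity.

If the proposition is false, then $Z$ consists either of one double component or of two components interchanged by $\varphi$. In the latter case they are interchanged by $\varphi^n$, which preserves classes. In both cases a component has half the class of $Z$. Forget one variable in each of $m-1$ blocks. The image of that component is then a hypersurface defined by an invariant of degree one in each of $n-m+1$ variables. This is impossible, because $n-m+1$ is odd.
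\end{proof}

\begin{theorem}\label{t:norm}
Let $n\ge3$ be odd, $q\ge13$, and $U$ scattered. Then, up to a constant,
\begin{equation}\label{e:norm}
\Delta=\prod_{i\in\ZZ/n}[w_i,w_{i+s}]\qquad\mbox{for some $s$ coprime to $n$.}
\end{equation}
\end{theorem}

\begin{proof}
It has to be proved that $m=n$ in Proposition \ref{p:factors}. This is clear for $n=3$, where $\Delta$ is a product of brackets. Let $n\ge5$ and $m<n$, so that $d=n-m\ge4$. It suffices to check the hypotheses of Theorem \ref{t:points}, for then $\Delta$ has more than $q+1$ rational zeros. If $m=1$, take $\Theta=1$, $H=\Delta$ and $Y=Z$.

If $m>1$, the component $Y$ is provided by Proposition \ref{p:stable}. Among $w_{d+1},\ldots,w_n$ there is exactly one variable $v_j$ of each block $B_j$. Let $\Theta$ be the product of the determinants of the slices of the $g_j$ in $(v_j,v_{j+1})$. Where $\Theta\neq0$, the equation $g_j=0$ expresses $v_{j+1}$ as the image of $v_j$ under a projectivity, whose entries are multilinear in the other variables of $B_j$ and $B_{j+1}$. Let $H=0$ be the equation stating that $w_{d+1}$ is fixed by the composition of the $m$ projectivities. It is nontrivial since $\dim Z=d$. Each variable occurs in two of the $g_j$, so $(\ast)$ holds.
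\end{proof}

\section{Subspaces whose determinant is a norm}\label{s:norm}

In this section $q$ is arbitrary, $n\ge3$ is odd, and $U$ satisfies \eqref{e:norm}. After multiplying the indices by a unit of $\ZZ/n$, it may be assumed that
\[
\Delta=\prod_i(w_i-w_{i+1}).
\]
The powers of $\varphi$ still induce all translations of $\ZZ/n$. The pairs $\{i,i+1\}$ are called \emph{edges}, and the \emph{arcs} of $I\subseteq\ZZ/n$ are its connected components. For a unit $h$, an \emph{$h$-interval} is an arithmetic progression with difference $h$. A \emph{zero} of $x\in V$ is an index $i$ with $x_i=0$. Put
\[
\cU(I)=\{x\in\cU\colon x_i=0\mbox{ for all }i\in I\},\qquad \mu(I)=n-|I|-\dim\cU(I).
\]
The function $\mu$ is translation invariant and submodular, that is,
\[
\mu(I\cap J)+\mu(I\cup J)\le\mu(I)+\mu(J).
\]
The annihilator $\cU^\perp\subseteq V^*$ is $\varphi$-stable too. It has the same determinant, by transposition of $M(w)$, and its function is $I\mapsto\mu(I^c)$. So each of the following statements has a \emph{dual}.

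Suppose that the vectors of $\cU$ supported in a given set form a one-dimensional space. Then this space has a generator $e$ fixed by $\varphi^n$. Its images under the powers of $\varphi$ will be called its \emph{translates}.

\begin{lemma}\label{l:basic}
\begin{enumerate}[(i)]
\item If $\emptyset\neq I\neq\ZZ/n$, then $I$ has at most $\mu(I)$ arcs.
\item For each unit $h$ there is an integer $c_h$, $1\le c_h\le(n-1)/2$, such that $\mu(I)=\min\{|I|,c_h,n-|I|\}$ for all $h$-intervals $I$.
\item If $e$ as above is supported in an $h$-interval of size at most $(n+1)/2$, then for each $j$ the $j$-th components of its translates span $V_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Let $w$ be zero on $I$ and generic elsewhere. The transpose of $M(w)$ kills $\cU^\perp(I^c)$, which has dimension $|I|-\mu(I)$. The corank of $M(w)$ is at most the multiplicity of $\Delta$ at $w$, that is, the number of edges contained in $I$.

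$(ii)$ On $h$-intervals, $\mu$ is a concave function of the size, by submodularity. Its increments lie in $\{1,0,-1\}$, and it vanishes at $0$ and $n$.

$(iii)$ Otherwise the span $W$ of the translates lies in a sum $W'$ of one-dimensional subspaces of the $V_j$. Looking at the supports, $\dim W>n/2$. So the map $W\to W'/W$ induced by any $w$ has a nonzero kernel, and $\Delta=0$.
\end{proof}

If $c_1\ge2$, then $(i)$ and $(ii)$ give
\begin{equation}\label{e:two}
\mu(I)\ge2\qquad\mbox{whenever }2\le|I|\le n-2,
\end{equation}
with equality for $|I|=2$ and $|I|=n-2$. In particular, no nonzero vector of $\cU$ or $\cU^\perp$ is then supported on a pair.

\begin{proposition}\label{p:small}
If $c_h\le2$ for some unit $h$, then $U$ is $\GL(2,q^n)$-equivalent to $U_f$ for one of the polynomials $f$ in \eqref{e:known}.
\end{proposition}

\begin{proof}
If $c_1=1$, let $e$ generate the vectors supported on $\{0,1\}$. The vectors $\sum_{i=0}^{n-1}\varphi^i(ue)$, $u\in\Fqn$, are fixed by $\varphi$. Therefore $U$ contains all vectors $ua+u^{q^s}b$, for some $s$ coprime to $n$ and some $a,b\in\Fqn^2$. These $a,b$ are independent by Lemma \ref{l:basic}~$(iii)$, so $U$ is of pseudoregulus type.

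Now let $c_1\ge2$ and $c_h=2$; if $n=5$, take $h=1$. The set $\{0,h,2h\}$ contains an edge, by Lemma \ref{l:basic}~$(i)$. For the rest of this proof divide the indices by $h$. Then $h$-intervals become intervals, and $\Delta=\prod(w_i-w_{i+r})$, where $r=1$, or $r=2$ and $n\ge7$.

There are translates $e^a\in\cU$, and likewise $\eps^a\in\cU^\perp$, supported on $\{a-1,a,a+1\}$ and nonzero at both ends. If $I$ is an interval with $2\le|I|\le n-2$, those with $a$ interior to $I$ form bases for the vectors of $\cU$ and of $\cU^\perp$ supported on $I$. Put
\[
L_j=e^{j+1}_j,\qquad M_j=e^j_j,\qquad R_j=e^{j-1}_j .
\]
By orthogonality, $\eps^{j-1}_j$ annihilates $L_j$, and $\eps^{j+1}_j$ annihilates $R_j$.

\medskip
\textsl{Case 1: $L_j$ and $R_j$ are proportional.} By Lemma \ref{l:basic}~$(iii)$, $M_j$ is independent of them. As above, $U$ is then equivalent to $U_f$ with $f=\delta x^{q^s}+x^{q^{n-s}}$, $\delta\neq0$ and $\gcd(s,n)=1$. Since $n$ is odd, only the two $n$-cycles contribute to $\det((w_i-w_j)a_{ij})$, which thus has the factor $\N_{q^n/q}(\delta)-1$. So $\N_{q^n/q}(\delta)\neq1$, and $f$ is of LP-type.

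\medskip
\textsl{Case 2: $L_j$ and $R_j$ are independent.} Let $w^0$ be $0$ on an interval $I$ as above, and $1$ on $I^c$. The kernel of $M(w^0)$ is $\cU(I)\oplus\cU(I^c)$, of dimension $n-4$, and similarly for the transpose. Hence the part of degree $n-4$ of $\Delta(w^0+w)$ is a nonzero constant times $\det\Lambda_I\det\Lambda_{I^c}$, where
\[
\Lambda_I=\bigl(\la\eps^a,we^b\ra\bigr)_{a,b\ \mathrm{interior\ to}\ I}.
\]
This matrix is tridiagonal. With $u_a=w_{a-1}-w_a$, the relations $\la\eps^a,e^b\ra=0$ show that its entries are
\[
\Lambda_{aa}=p_au_a+p_a'u_{a+1},\qquad\Lambda_{a,a+1}=b_au_{a+1},\qquad\Lambda_{a+1,a}=b_a'u_{a+1},
\]
where
\[
p_a=\la\eps^a_{a-1},L_{a-1}\ra\neq0,\qquad b_a=-\la\eps^a_{a+1},M_{a+1}\ra,\qquad b'_a=\la\eps^{a+1}_a,M_a\ra .
\]
The monomial $\prod u_a$, over the interior indices, has coefficient $\prod p_a\neq0$ in $\det\Lambda_I$. So $\Delta$ has multiplicity $n-4$ at $w^0$, and this forces $r=2$.

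Taking $|I|=3$, one sees that $\Lambda_{aa}$ is a multiple of $u_a+u_{a+1}$. Taking $|I|=4$, one sees that $\Lambda_{11}\Lambda_{22}-b_1b_1'u_2^2$ is a multiple of $(u_1+u_2)(u_2+u_3)$. Hence $b_1b_1'=0$, that is, $M_j$ is a multiple of $L_j$ or of $R_j$. Up to reversing the indices, $M_j=m_jL_j$, and $m_j\neq0$ by \eqref{e:two}.

The $e^a$ form a basis of $\cU$. For $x=\sum\xi_ae^a$ and $y=\sum\eta_ae^a$, the equation $y=wx$ reads
\[
\eta_{j-1}=w_j\xi_{j-1},\qquad (w_{j+2}-w_j)\xi_{j+1}+m_j(w_{j+1}-w_j)\xi_j=0 .
\]
So $\Delta$ is proportional to $\prod(w_{j+2}-w_j)+\prod m_j(w_{j+1}-w_j)$, which contradicts $r=2$.
\end{proof}

\emph{From now on assume that $c_h\ge3$ for all units $h$}, so that $n\ge7$. This will lead to a contradiction. Call $I$ \emph{low} if $3\le|I|\le n-3$ and $\mu(I)=2$. A low set is not an $h$-interval, and it has exactly two arcs. By \eqref{e:two} and submodularity,
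\begin{equation}\label{e:uncross}
\mu(I)=\mu(J)=2,\ \ |I\cap J|\ge2,\ \ |I\cup J|\le n-2\ \Longrightarrow\ \mu(I\cap J)=\mu(I\cup J)=2 .
\end{equation}

\begin{lemma}\label{l:low}
\begin{enumerate}[(i)]
\item Every low set has size $3$ or $n-3$. For $n=7$ there are none.
\item A triple and its complement are never both low.
\item A pair lies in at most one low triple, and in at most one triple with low complement. Some pair that is not an edge lies in no low triple.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Let $I$ be low with $4\le|I|\le n-4$, so that $n\ge9$. By \eqref{e:uncross}, one may replace $I$ repeatedly by $I\cap(I+1)$, shortening both arcs, until $|I|$ is $4$ or $5$. The arcs cannot then have sizes $4$ and $1$, since one more step would give a low interval. So their sizes differ by at most two. Dually, the same holds for the two arcs of $I^c$.

Let $h=(n+1)/2$. As $n$ is odd, these conditions leave, up to translation and reflection, only
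\[
I=h\cdot\{0,1,2,3\},\quad h\cdot\{0,1,2,3,4\},\quad h\cdot\{0,1,2,4\},\quad h\cdot\{0,1,2,3,5\}.
\]
The first two are $h$-intervals. By \eqref{e:uncross}, $I\cup(I+h)$ in the third case and $I\cap(I+h)$ in the fourth are low $h$-intervals. This is a contradiction.

Let $n=7$, and suppose that there is a low set. Up to duality and reflection, $\cU$ contains a vector $e$ with support $\{0,2,3\}$. It has translates $e'$ and $e''$ with supports $\{0,4,6\}$ and $\{0,1,5\}$. The triples $\{4,5,6\}$, $\{1,2,3\}$, $\{1,4,5\}$, $\{2,3,6\}$ are arithmetic progressions. So the corresponding spaces $\cU(I)$ have dimension one, and they are generated by $e,e',e,e''$, respectively.

Let $w$ be $\infty$ on the first triple, $0$ on the second, and $w_0=1$. Since $\Delta(w)=0$, the map \eqref{e:delta} is singular, so $e_0$ and $e'_0$ are proportional. The last two triples show the same for $e_0$ and $e_0''$. This contradicts Lemma \ref{l:basic}~$(iii)$.

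$(ii)$ Otherwise there are $e\in\cU$ and $\eps\in\cU^\perp$ with the same support $I=\{0,1,a\}$, which is not an arithmetic progression. Thus $I$ lies in an interval of size at most $(n+1)/2$, and distinct translates of $I$ share at most one index. At a given index, the component of each of the three translates of $\eps$ annihilates the components of two of the three translates of $e$. So the latter are pairwise proportional, contradicting Lemma \ref{l:basic}~$(iii)$ again.

$(iii)$ One may assume $n\ge9$. The first assertion follows from $(i)$, \eqref{e:uncross} and duality. Since every low triple contains an edge, all low triples are translates of one another. They account for at most three of the $(n-1)/2\ge4$ differences $\pm i$, including $\pm1$.
\end{proof}

For $x\in\cU$ define
\[
T(x)=\{y\in\cU\colon x_j\mbox{ and }y_j\mbox{ are linearly dependent for all }j\}.
\]
Here and below scalars are extended as needed. A vector is called generic in a subspace if it spans a generic point of the associated projective space. If $P$ is a pair, then $\cU(P)$ has dimension $n-4$, and by \eqref{e:two} its generic vector $x$ has no zeros outside $P$. Moreover, $\dim T(x)\ge2$.

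\begin{lemma}\label{l:zeros}
Let $P$ be a pair and $x$ generic in $\cU(P)$. Let $x'\neq0$ be a vector whose set of zeros $J$ has size at least two, and assume one of the following:
\begin{enumerate}[(a)]
\item $P$ lies in no low triple, and $x'\in T(x)$;
\item $P\cup\{a\}$ is a low triple, $x'\in\cU^\perp(P)$, and $\la x'_j,x_j\ra=0$ for all $j$.
\end{enumerate}
Then $|J|=2$, and $x'$ is generic in $\cU(J)$ or in $\cU^\perp(J)$, respectively.
\end{lemma}

\begin{proof}
For $R\subseteq P^c$ let $t(R)$ be the transcendence degree of the points $\la x_j\ra\in\PP(V_j)$, $j\in R$. First,
\begin{equation}\label{e:rado}
t(R)=|R|\quad\mbox{if }\mu(P\cup R')\ge3\mbox{ for all nonempty }R'\subseteq R .
\end{equation}
Indeed, let $W_j$ be the image of $V_j^*$ in the dual of $\cU(P)$. The hypothesis says that any $i\ge1$ of the $W_j$, $j\in R$, span a space of dimension at least $i+1$. By Rado's theorem \cite{Ra}, a family of subspaces has linearly independent representatives if any $i$ of them span dimension at least $i$. Apply this with one $W_j$ listed twice. It follows that, for generic points $z_i\in\PP(V_i)$, the conditions $y_i\in z_i$ ($i\in R$) on $y\in\cU(P)$ do not force $y_j=0$. This holds for each $j\in R$, so $y\mapsto(\la y_i\ra)_{i\in R}$ is dominant, and \eqref{e:rado} is proved.

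Now let $R$ be the complement of $J\cup P$ in case $(a)$, and of $J\cup\{a\}$ in case $(b)$. For $j\in R$ the point $\la x_j\ra$ is determined by $\la x'\ra$. So
\begin{equation}\label{e:t}
t(R)\le n-|J|-\mu'-1\le n-|J|-3<|R|,
\end{equation}
where $\mu'$ is $\mu(J)$ in case $(a)$ and $\mu(J^c)$ in case $(b)$. By \eqref{e:rado} and Lemma \ref{l:low}, every subset $R_0\subseteq R$ of size at most $n-6$ has $t(R_0)=|R_0|$. The same holds for size $n-5$, unless $P\cup R_0$ is low. In particular $|R|\ge n-5$.

If $|R|=n-5$, then $P\cup R$ is low and $t(R)=n-6$, whence $|J|+\mu'\le5$. As $|R^c|=5$, this is only possible in case $(a)$, with $J$ a low triple disjoint from $P$. But then $J^c=P\cup R$ is low too, against Lemma \ref{l:low}~$(ii)$.

So $|R|\ge n-4$. By Lemma \ref{l:low}~$(iii)$, there is an $R_0\subset R$ of size $n-5$ such that $P\cup R_0$ is not low. Thus $t(R)\ge n-5$. By \eqref{e:t}, $|J|=2$ and $\la x'\ra$ has transcendence degree $n-5$, as required.
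\end{proof}

\begin{proposition}\label{p:large}
It is impossible that $c_h\ge3$ for all units $h$.
\end{proposition}

\begin{proof}
Let $\cX$ be the variety of the two-dimensional subspaces $S\subseteq\cU$ whose image in each $V_j$ has dimension at most one. It is defined by $n$ equations in a Grassmannian, so its components have dimension at least $n-4$. A basis of any $S\in\cX$ lies in the kernel of \eqref{e:delta} for some $w$, and then $w_i=w_{i+1}$ for some $i$. Therefore
\begin{equation}\label{e:edge}
\mbox{each }S\in\cX\mbox{ meets }\cU(J)\mbox{ nontrivially for some edge }J .
\end{equation}
These conditions are closed, so a single edge serves for all members of an irreducible family.

\medskip
\textsl{Step 1: if $J$ is an edge and $x'$ is generic in $\cU(J)$, then $\dim T(x')\ge3$.} Let $P$ be a pair that is not an edge and lies in no low triple. Take $x$ generic in $\cU(P)$, and $S\in\cX$ containing $x$. Choose a component $\cX_0$ of $\cX$ through $S$, and an edge $J$ that serves for $\cX_0$. As $x\notin\cU(J)$, the space $S\cap\cU(J)$ is generated by a single vector $x'$. This is generic in $\cU(J)$, by Lemma \ref{l:zeros}.

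Near $S$, intersection with $\cU(J)$ is a morphism from $\cX_0$ to $\PP(\cU(J))=\PP^{n-5}$. Its fibre through $S$ has positive dimension, whence $\dim T(x')\ge3$. By translation this holds for every edge.

\medskip
\textsl{Step 2: there are no low triples.} Suppose that $J\cup\{a\}$ is one, $J$ being an edge, and let $x$ be generic in $\cU(J)$. By Step 1, the $n-2$ linear conditions defining $T(x)$ are dependent. A relation among them is a nonzero $\xi\in\cU^\perp(J)$ with $\la\xi_j,x_j\ra=0$ for all $j$. By Lemma \ref{l:zeros}, $\xi$ is generic in $\cU^\perp(J)$.

The image of $\cU(J)$ in $V_a$ is a one-dimensional space defined over $K$, and $\xi_a$ annihilates it. So the image of $\cU^\perp(J)$ in $V_a^*$ has dimension one as well. This means that the complement of $J\cup\{a\}$ is low, against Lemma \ref{l:low}~$(ii)$. Consequently, case $(a)$ of Lemma \ref{l:zeros} applies to all pairs.

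\medskip
\textsl{Step 3.} Let $P=\{0,2\}$, and let $J$ be $\{3,4\}$ or $\{4,5\}$. Take $x'$ generic in $\cU(J)$. Vanishing on $P$ imposes two conditions on $T(x')$, so by Step 1 there is a nonzero $x\in T(x')\cap\cU(P)$. It is generic in $\cU(P)$ by Lemma \ref{l:zeros}, and $x'\in T(x)$.

Hence, for any generic $x\in\cU(P)$, the space $T(x)$ contains a nonzero vector vanishing on $\{3,4\}$ and one vanishing on $\{4,5\}$. By Lemma \ref{l:zeros} they have no further zeros, and so they are independent. Since $x_4\neq0$, it follows that $\dim T(x)\ge3$.

Apply \eqref{e:edge} to the irreducible family of all $S$ with $x\in S\subseteq T(x)$. There is an edge $J'$ such that $T(x)=\la x\ra\oplus(T(x)\cap\cU(J'))$. The second summand has dimension at least two. So it contains a nonzero vector that also vanishes at a prescribed index outside $J'\cup P$. This vector has three zeros, contradicting Lemma \ref{l:zeros}.
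\end{proof}

\section{Classification of linear sets and MRD-codes}

Theorem \ref{t:norm} and Propositions \ref{p:small} and \ref{p:large} give the main result.

\begin{theorem}\label{t:main}
Let $n\ge3$ be odd and $q\ge13$. A $q$-polynomial over $\Fqn$ is scattered if and only if it is equivalent to
\[
x^{q^s}\qquad\mbox{or}\qquad\delta x^{q^s}+x^{q^{n-s}},
\]
where $\gcd(s,n)=1$ and $\N_{q^n/q}(\delta)\notin\{0,1\}$. In particular, every maximum scattered $\Fq$-linear set of $\PG(1,q^n)$ is of pseudoregulus type or of LP-type.
\end{theorem}

A linear MRD-code with parameters $(n,n,q;n-1)$ and left idealiser isomorphic to $\Fqn$ is equivalent to $\cC_f$ for a scattered $f$ \cite[Proposition 6.1]{CMPZ}, and equivalent polynomials give equivalent codes \cite{Sh}. The codes arising from \eqref{e:known} are equivalent to the generalized twisted Gabidulin codes $\la x^{q^s},x+\delta x^{q^{2s}}\ra_{\Fqn}$, the case $\delta=0$ being that of the generalized Gabidulin codes.

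Delsarte duality interchanges the MRD-codes of minimum distance $3$ and $n-1$, and transposes the left idealiser. Up to equivalence it preserves the class of generalized twisted Gabidulin codes \cite{LTZ,Sh}. Hence the following holds.

\begin{theorem}
Let $n\ge5$ be odd, $q\ge13$, and $d\in\{3,n-1\}$. Every $\Fq$-linear MRD-code with parameters $(n,n,q;d)$ and left idealiser isomorphic to $\Fqn$ is equivalent to a generalized Gabidulin code or to a generalized twisted Gabidulin code.
\end{theorem}

\begin{remark}
The assumption $q\ge13$ is used only through Theorem \ref{t:points}. In view of \cite{LoPe,Pa}, the cases with odd $n$ that are left open are those with $n\ge7$ and $q\in\{3,4,5,7,8,9,11\}$. No classification is claimed for even $n$. In that case Theorem \ref{t:points} still shows that $\Delta$ is reducible for every scattered polynomial, provided that $n\ge6$ and $q\ge13$.
\end{remark}

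\end{document}
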